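\documentclass[10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,natbib,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bzero}{\mathbf{0}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\med}{\mathrm{med}}
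\newcommand{\Move}{\textsc{Move}}
\newcommand{\inner}[1]{\langle #1\rangle}

\title{The Complexity of Goldstein Stationarity at Every Radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the dimension-free oracle complexity of finding a $(\delta,\eps)$-Goldstein stationary point of an $L$-Lipschitz function with initial gap $\Delta$ is
\[
\frac{\Delta L^2}{\delta\eps^3}\cdot\exp\left(-\frac{\eps}{L}\sqrt{\log\frac{\Delta}{\delta\eps}}\right),
\]
up to absolute constants in front and in the exponent, for all nontrivial parameter values. The lower bound holds for every randomized algorithm with a local oracle, and the upper bound is attained by a new first-order method. Consequently, the familiar rate $\Delta L^2\delta^{-1}\eps^{-3}$ is optimal exactly when $\log(\Delta/\delta\eps)=O(L^2/\eps^2)$. With exact gradients, its optimality was previously known only for zero-respecting algorithms and in the exponentially smaller range $\Delta/\delta\eps=O(L^2/\eps^2)$. We obtain the same characterization for $(\lambda,\eps)$-stationarity.
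\end{abstract}

\section{Introduction}

We study how many oracle queries it takes to find an approximately stationary point of a Lipschitz function $f:\R^d\to\R$, with no convexity or smoothness assumption. In this generality, even approaching a point with a small subgradient can take exponentially many queries \citep{ks22}. \citet{zhang20} therefore proposed to look for a $(\delta,\eps)$-Goldstein stationary point, around which some average of gradients from a $\delta$-ball has norm at most $\eps$ \citep{goldstein77}. For an $L$-Lipschitz function with initial gap $\Delta$, the problem is governed by the two ratios
\[
A:=\frac{L^2}{\eps^2}~,\qquad B:=\frac{\Delta}{\delta\eps}~.
\]
Randomized methods solve it in any dimension with $O(AB)=O(\Delta L^2\delta^{-1}\eps^{-3})$ queries \citep{zhang20,davis22,tian22}, even from stochastic gradients \citep{cutkosky23}. Deterministic methods need a number of queries that is exponential in the dimension \citep{kornowski26b,ding26}.

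Recently, \citet{kornowski26} proved that $\Omega(AB)$ queries are necessary even when gradients are exact. That theorem has two hypotheses. The algorithm must be zero-respecting, and the radius must satisfy $\delta\gtrsim\Delta\eps/L^2$, which is to say $B\lesssim A$. The first hypothesis was expected to be removable by standard reductions. The second is more serious: with $L=\Delta=1$ it excludes every $\delta\ll\eps$. It also appears in the stochastic lower bound of \citet{cutkosky23}. For stochastic zero-order oracles, \citet{xia26} extend the linear dependence on $B$ to $B\leq A^p$ for any fixed $p$, with constants that depend on $p$. For unrestricted $B$ they obtain a logarithmic dependence, and they list the removal of the restriction in their model as an open problem. This leads to the following question:

\begin{center}
\begin{minipage}{0.88\linewidth}
\textit{Is $\Delta L^2\delta^{-1}\eps^{-3}$ the optimal rate for all randomized algorithms and all radii $\delta$? If not, where does it stop being optimal, and what replaces it?}
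\end{minipage}
\end{center}

We show that the rate is optimal as long as $B\leq e^{O(A)}$, and no further. The complexity in the whole range is $AB\exp(-\Theta(\sqrt{\log(B)/A}))$, up to constant factors. The lower bound comes from a new hard function whose Lipschitz constant does not grow with the length of its chain. The upper bound comes from an algorithm that extrapolates its own trajectory at all scales. Table~\ref{tab} compares these results with earlier ones. We also transfer both bounds to the $(\lambda,\eps)$-stationary points of \citet{zhang24}.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
Range & Known lower bound & Known upper bound & This paper\\
 & (zero-respecting) & & (all randomized algorithms)\\
\hline
$B\lesssim A$ & $\Omega(AB)$ & $O(AB)$ & $\Theta(AB)$\\
$A\ll B\leq e^{O(A)}$ & $\Omega(A^2)$ & $O(AB)$ & $\Theta(AB)$\\
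$\log B\gg A$ & $\Omega(A^2)$ & $O(AB)$ & $AB\,e^{-\Theta(\sqrt{\log(B)/A})}$\\
\hline
\end{tabular}
\caption{Dimension-free complexity of Goldstein stationarity with an exact oracle. The $\Omega(A^2)$ entries follow from \citet{kornowski26} by decreasing $\Delta$.}
\label{tab}
\end{table}

\section{Preliminaries}

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$ and $[a]_+=\max\{a,0\}$, the latter acting on vectors entry by entry. Norms are Euclidean unless indicated, $\BB(\bx,r)$ is a closed ball, and $\bone$ is the all-ones vector. A vector is called nonnegative if all its entries are. Constants hidden by $O,\Omega,\Theta,\lesssim$ are absolute.

\paragraph{Nonsmooth Optimization.}
Let $\cF_d(L,\Delta)$ be the class of $L$-Lipschitz functions $f:\R^d\to\R$ with $f(\bzero)-\inf f\leq\Delta$. The Clarke subdifferential $\partial f(\bx)$ is the convex hull of all limits of gradients at points tending to $\bx$. Any null set of points may be ignored in this definition \citep[Theorem 2.5.1]{clarke90}. Hence a linear inequality that holds for $\nabla f$ almost everywhere in an open set holds for all subgradients at points of that set. We let $\partial_\delta f(\bx)$ be the convex hull of $\bigcup_{\by\in\BB(\bx,\delta)}\partial f(\by)$.

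\begin{definition}
A point $\bx$ is \emph{$(\delta,\eps)$-Goldstein stationary} if $\inf\{\|\bg\|:\bg\in\partial_\delta f(\bx)\}\leq\eps$. It is \emph{$(\lambda,\eps)$-stationary} if $\inf\{\|\E\bg\|+\lambda\E\|\bx-\by\|^2\}\leq\eps$, where the infimum is over random pairs $(\by,\bg)$ with $\bg\in\partial f(\by)$ almost surely.
\end{definition}

The second notion is that of \citet{zhang24}, in the form used by \citet{kornowski26}. If $A\leq1$ or $B\leq1$, then $\bzero$ is already Goldstein stationary. (For $B\leq1$, a step of length $\delta$ from a non-stationary point would decrease $f$ by more than $\delta\eps\geq\Delta$.) So only $\eps<\min\{L,\Delta/\delta\}$ is of interest.

\paragraph{Algorithms.}
A randomized algorithm chooses each iterate $\bx_t\in\R^d$ as a measurable function of a random seed and the earlier oracle responses. Iterates are otherwise unrestricted, and the output counts as an iterate. For the lower bound we use the strongest \emph{local} oracle, which returns the germ of $f$ at $\bx_t$, that is, the class of functions agreeing with $f$ in some neighborhood of $\bx_t$. The germ determines $f(\bx_t)$, $\partial f(\bx_t)$ and all derivatives that exist. For the upper bound we only need function values, and gradients at points of differentiability.

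Let $\cQ(L,\Delta,\delta,\eps)$ be the least $Q$ with the following property: in every dimension, some randomized algorithm has a $(\delta,\eps)$-Goldstein stationary point among its first $Q$ iterates with probability at least $2/3$, for each $f\in\cF_d(L,\Delta)$. Our bounds on $\cQ$ hold for either oracle.

\section{Main Results}

We begin with the lower bound.

\begin{theorem}\label{thm:lower}
There are absolute constants $c,C>0$ with the following property. Let $\eps\leq c\min\{L,\Delta/\delta\}$ and $p\in(0,\frac12)$. Then there is a distribution on $\cF_d(L,\Delta)$, with $d=O(A^5B^3\log(AB/p))$, such that for every randomized algorithm with a local oracle, with probability at least $1-p$, none of the first
\[
c\,AB\exp\left(-C\sqrt{\log(B)/A}\right)
\]
iterates is $(\delta,\eps)$-Goldstein stationary.
\end{theorem}

The exponential factor cannot be removed.

\begin{theorem}\label{thm:upper}
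There are absolute constants $c,C>0$ with the following property. Let $\eps\leq\min\{L,\Delta/\delta\}$. For every $d$ and every $f\in\cF_d(L,\Delta)$, the algorithm of Section~\ref{sec:upper} almost surely returns a $(\delta,\eps)$-Goldstein stationary point, and its expected number of value and gradient queries is at most
\[
C\,AB\exp\left(-c\sqrt{\log(B)/A}\right).
\]
\end{theorem}

Together with Markov's inequality, the two theorems answer the question from the introduction.

\begin{corollary}
For some absolute constants $c,C>0$ and all $\eps\leq c\min\{L,\Delta/\delta\}$,
\[
c\,e^{-C\frac{\eps}{L}\sqrt{\log(\Delta/\delta\eps)}}
~\leq~\frac{\cQ(L,\Delta,\delta,\eps)}{\Delta L^2\delta^{-1}\eps^{-3}}~\leq~
C\,e^{-c\frac{\eps}{L}\sqrt{\log(\Delta/\delta\eps)}}~.
\]
In particular, $\cQ=\Theta(\Delta L^2\delta^{-1}\eps^{-3})$ if and only if $\log(\Delta/\delta\eps)=O(L^2/\eps^2)$.
\end{corollary}

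For example, with $L=\Delta=1$ the rate $\delta^{-1}\eps^{-3}$ is optimal all the way down to $\delta=e^{-1/\eps^2}$. For fixed small $\eps$ and $\delta\to0$, the complexity is $\delta^{-1}e^{-\Theta(\sqrt{\log(1/\delta)})}$, which is $o(1/\delta)$.

We now describe the ideas, starting with the lower bound. From \citet{kornowski26} we take the division of the coordinates into blocks of length $n\approx A$, and the shifted median that releases one coordinate of a block per query. (\citealp{lipan26} use a related block structure for weakly convex functions.) In that construction, each of $B$ orthogonal blocks contributes a decrease of order $\delta\eps$ over a distance of order $\delta$. The function thus drops by $B\delta\eps$ over a distance $\delta\sqrt B$, which forces $B\lesssim A$. A longer chain needs a different way of linking the blocks.

Normalize $L,\delta\approx1$ and $\eps\approx\gamma=n^{-1/2}$. A first version of our function is the negative of
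\[
\min_T\ \{8\gamma T+h_T(\bz)+N_T(\bz)\}~,
\]
where $h_T$ is essentially the median of block $T$, and $N_T$ is the norm of the positive part of all later blocks. Being a minimum of $O(1)$-Lipschitz functions, this is $O(1)$-Lipschitz for any number of blocks. The danger is that many indices $T$ tie and their gradients average to a short vector. However, the gradients of $N_T$ and $N_{T'}$ are correlated whenever $N_T\approx N_{T'}$. There are only $K\approx\log B$ dyadic scales, so averages have norm $\Omega(K^{-1/2})$. This suffices when $\log B\lesssim A$.

For larger $K$ we raise the term $8\gamma$ per block by a factor $e^{\Xi}$, where $\Xi\approx\gamma\sqrt K$, and let the minimizer buy discounts. By paying about $\mu N_t$, it multiplies all terms after block $t$ by $e^{-400\mu}$, until they are back at $8\gamma$. If indices at distant scales tie, then the later ones must have bought discounts, and this gives their gradients a common direction (Lemma~\ref{lem:ties}). If instead the discounts are exhausted, then the gradient has weight $\gamma\sqrt K$ on $K$ scales, and so has norm $\Omega(\gamma)$. The price is a chain that is shorter by the factor $e^\Xi$.

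The algorithm shows that this price must be paid. After a displacement $\bu$, it tests with one function value whether repeating $\bu$ is nearly as good, and if so it skips the work of the next move. If the test fails, Lipschitz continuity forces the next move to differ from $\bu$. The trajectory then bends, and the parallelogram law improves the ratio of decrease to distance. This ratio cannot improve forever, so many tests succeed. The underlying principle, that a Lipschitz map is nearly affine at most scales, is classical in quantitative differentiation \citep{dorronsoro85,bates99}.

Both bounds carry over to the relaxed notion of stationarity.

\begin{theorem}\label{thm:lambda}
Let $B_\lambda:=\Delta\sqrt\lambda\,\eps^{-3/2}$, and let $\eps\leq c\min\{L,\Delta^{2/3}\lambda^{1/3}\}$ for a small absolute constant $c$. Then Theorems~\ref{thm:lower} and~\ref{thm:upper} hold for $(\lambda,\eps)$-stationary points, with $B_\lambda$ in place of $B$. In particular, the rate $\Delta L^2\sqrt\lambda\,\eps^{-7/2}$ is optimal if and only if $\log B_\lambda=O(A)$.
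\end{theorem}

The corresponding lower bound of \citet{kornowski26} assumes $B_\lambda\lesssim A$ and a zero-respecting algorithm.

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:lower}}

We first build a function in the standard basis, and then hide and rescale it. Fix integers $S\geq10$ and $K\geq1$ and an odd integer $n\geq10^{10}$, all chosen at the end, and put
\[
\gamma:=n^{-1/2}\leq10^{-5},\qquad \eta:=\frac{\gamma}{100n},\qquad \Xi:=10+400\gamma\sqrt K,\qquad \bar P:=8\gamma Se^{\Xi}.
\]
Our choice will satisfy
\begin{equation}\label{eq:K}
2^{K-1}\geq\bar P+11~.
\end{equation}
Write $\bz\in\R^{Sn}$ as $(\bz^1,\dots,\bz^S)$ with $\bz^t\in\R^n$. For $t\in[S]$, let $\bp_t(\bz)$ be the vector that equals $[\bz-\eta\bone]_+$ on blocks $t+1,\dots,S$ and is zero elsewhere. Define
\begin{align*}
N_t(\bz)&:=\|\bp_t(\bz)\|~,& \nu(\bz)&:=\|[-\bz-\eta\bone]_+\|~,\\
\med_t(\bz)&:=\mathrm{median}_{j\in[n]}\,(z^t_j+6\eta j)~,& m_t(\bz)&:=[6\gamma+\med_t(\bz)]_+~.
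\end{align*}
All of these maps are $1$-Lipschitz, and $N_1\geq\dots\geq N_S=0$. Set $h_S=\kappa_S=0$, and for $t<S$,
\[
h_t:=\min\{m_t,\ m_{t+1}+\gamma\}~,\qquad \kappa_t:=h_t+\gamma N_t+[N_t-10]_+~.
\]
At least half of the entries that define a median are no smaller than it, and $(6n+1)\eta\leq0.07\gamma$. Therefore $\med_{t+1}\leq0.07\gamma+\sqrt2\gamma N_t$, and $0\leq h_t\leq\gamma(8+2N_t)$. It follows that
\begin{equation}\label{eq:kappa}
\kappa_t\geq[N_t-10]_+~,\qquad \kappa_t\leq38\gamma\ \text{ if }N_t\leq10~,\qquad \kappa_t\leq2N_t\ \text{ if }N_t>10~.
\end{equation}

A \emph{plan} is a pair $(T,\mu)$, where $T\in[S]$ and $\mu=(\mu_{k,t})$ is an array of nonnegative weights indexed by \emph{scales} $k\in\{0,\dots,K-1\}$ and blocks $t\in[S]$. We require that $\mu_{k,t}=0$ for $t\geq T$, and that $\mu_k:=\sum_t\mu_{k,t}$ satisfies $\sum_k\mu_k^2\leq1$. We write $|\mu|:=\sum_k\mu_k$, and $\mu(\mathcal K):=\sum_{k\in\mathcal K}\mu_k$ for a set $\mathcal K$ of scales. Define
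\begin{align*}
\Gamma_s(\mu)&:=8\gamma\exp\Big(\Big[\Xi-400\sum_k\sum_{t<s}\mu_{k,t}\Big]_+\Big)~,\\
V_{T,\mu}(\bz)&:=\sum_{s=1}^T\Gamma_s(\mu)+\sum_{k,t}\mu_{k,t}\big(2^k+2^{-k}N_t(\bz)^2\big)+\sum_k2^k\mu_k^2~,\\
P_{T,\mu}(\bz)&:=V_{T,\mu}(\bz)+\kappa_T(\bz)~.
\end{align*}
The unscaled hard function is
\[
F(\bz):=\bar P-P(\bz)+\nu(\bz)~,\qquad\text{where}\quad P(\bz):=\min_{(T,\mu)}P_{T,\mu}(\bz)~.
\]
The set of plans is compact, so the minimum is attained and $P$ is locally Lipschitz. A minimizing plan is called \emph{active} at $\bz$. The plan $(S,0)$ shows that $0\leq P\leq\bar P$. Thus $F\geq0$ and $F(\bzero)\leq\bar P$.

For $t\leq T$, let $\mu^{<t}$ be $\mu$ with all weights on blocks $t,t+1,\dots$ set to zero. Then $(t,\mu^{<t})$ is a plan, and dropping nonnegative terms gives
\begin{equation}\label{eq:trunc}
V_{t,\mu^{<t}}(\bz)+\sum_{s=t+1}^T\Gamma_s(\mu)\leq P_{T,\mu}(\bz)~.
\end{equation}

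\begin{lemma}\label{lem:active}
Let $(T,\mu)$ be active at $\by$.
\begin{enumerate}[label=(\roman*)]
\item For every $t\leq T$, we have $8\gamma(T-t)\leq\sum_{s=t+1}^T\Gamma_s(\mu)\leq\kappa_t(\by)$.
\item If $\mu_{k,t}>0$, then $N_t(\by)>10$, and $2^k/1000\leq N_t(\bz)\leq1000\cdot2^k$ for all $\bz\in\BB(\by,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from \eqref{eq:trunc} and $P_{T,\mu}(\by)\leq V_{t,\mu^{<t}}(\by)+\kappa_t(\by)$.

For (ii), decrease $\mu_{k,t}$ by a small $\xi>0$. This saves at least $\xi(2^k+2^{-k}N_t(\by)^2)$. It multiplies each $\Gamma_s$ with $s>t$ by at most $e^{400\xi}$, and leaves the other $\Gamma_s$ unchanged. By optimality and (i), letting $\xi\to0$ gives
\[
2^k+2^{-k}N_t(\by)^2\leq400\,\kappa_t(\by)~.
\]
The left side is at least $1>400\cdot38\gamma$. By \eqref{eq:kappa}, this forces $N_t(\by)>10$, and then the right side is at most $800N_t(\by)$. Hence $2^k/800\leq N_t(\by)\leq800\cdot2^k$. On $\BB(\by,1)$, the value of $N_t$ changes by at most a tenth of $N_t(\by)$.
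\end{proof}

\begin{lemma}\label{lem:orth}
Let $\alpha_{k,t}\geq0$ vanish unless $N_t(\bz)\leq1000\cdot2^k$, and let $\alpha_k:=\sum_t\alpha_{k,t}$. Then
\[
\Big\|\sum_{k,t}\alpha_{k,t}2^{-k}\bp_t(\bz)\Big\|\leq2000\Big(\sum_k\alpha_k^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $\inner{\bp_t(\bz),\bp_{t'}(\bz)}=\min\{N_t(\bz),N_{t'}(\bz)\}^2$. So the squared norm is at most $10^6\sum_{k,k'}\alpha_k\alpha_{k'}2^{-|k-k'|}\leq3\cdot10^6\sum_k\alpha_k^2$.
\end{proof}

Call $\by$ \emph{generic} if $P$ is differentiable at $\by$, no coordinate of $\by$ equals $\pm\eta$, the entries defining each median are distinct, and $\med_t\neq-6\gamma$, $m_t\neq m_{t+1}+\gamma$ and $N_t\neq10$ for all $t$. Almost every point is generic. At a generic point, $\nu$ and all $P_{T,\mu}$ are differentiable. If $(T,\mu)$ is active there, then $P_{T,\mu}-P$ is minimized at $\by$, so
\begin{equation}\label{eq:grad}
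\nabla P(\by)=\nabla h_T(\by)+\big(\gamma+\mathbb{I}[N_T(\by)>10]\big)\frac{\bp_T(\by)}{N_T(\by)}+2\sum_{k,t}\mu_{k,t}2^{-k}\bp_t(\by)~.
\end{equation}
The middle term is read as zero if $N_T(\by)=0$, and $\nabla h_T(\by)$ is either zero or a standard basis vector. All three terms are nonnegative, and so is $-\nabla\nu(\by)$. Hence $-\nabla F(\by)$ is nonnegative.

\begin{lemma}\label{lem:lip}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item $F$ is $4004$-Lipschitz.
\item If $(T,\mu)$ is active at some point of $\BB(\bx,10^{-4})$, then $P_{T,\mu}(\bx)\leq P(\bx)+1$.
\item At every generic $\by$, we have $|F(\by)-\inner{\nabla F(\by),\by}|\leq E:=10^7\,2^K\sqrt{Sn}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(T,\mu)$ be active at $\by$. By Lemmas~\ref{lem:active}(ii) and~\ref{lem:orth}, $\|\nabla V_{T,\mu}\|\leq4000$ on $\BB(\by,1)$. Since $\kappa_T$ is $3$-Lipschitz, $P_{T,\mu}$ is $4003$-Lipschitz on that ball. So $\|\nabla P\|\leq4003$ almost everywhere, and $P$ is $4003$-Lipschitz. This gives (i). It also gives (ii), since $2\cdot4003\cdot10^{-4}<1$.

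For (iii), we claim that $|y_i|\leq1000\cdot2^K$ whenever $\partial_iP(\by)\neq0$. Consider the three terms of \eqref{eq:grad}. For the first, coordinate $i$ attains a median with $0<m_t\leq h_T\leq\bar P$. For the second, $0<y_i-\eta\leq N_T\leq\bar P+10$ by \eqref{eq:kappa}. In both cases \eqref{eq:K} gives the claim. For the third, use Lemma~\ref{lem:active}(ii). Thus $|\inner{\nabla P(\by),\by}|\leq4003\cdot1000\cdot2^K\sqrt{Sn}$. It remains to add $|\bar P-P|\leq2^K$ and $|\nu(\by)-\inner{\nabla\nu(\by),\by}|=\eta\|\nabla\nu(\by)\|_1\leq\eta\sqrt{Sn}$.
\end{proof}

The next lemma is the chain property. It says that a query exposes at most one new coordinate.

\begin{lemma}\label{lem:chain}
Let $t\leq S-5$. Let $I$ consist of all coordinates of blocks $1,\dots,t-1$ and at most $(n-1)/2$ coordinates of block $t$, and let $\ba\in\R^{Sn}$ be supported on $I$. Then there is a coordinate $i^*$ of block $t$ such that, on the open cube $\{\bz:\|\bz-\ba\|_\infty<\eta\}$, the function $F$ depends only on the coordinates in $I\cup\{i^*\}$. Moreover, $N_{S-5}=0$ on this cube.
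\end{lemma}

\begin{proof}
On the cube, $\nu$ and all $N_s$ depend only on the coordinates in $I$, and $N_s=0$ for $s\geq t$. In each of the blocks $t$ and $t+1$, more than half of the entries defining the median lie in $(0,0.07\gamma)$. So $m_t,m_{t+1}\in(6\gamma,6.07\gamma)$, and $\kappa_t=h_t=m_t<8\gamma$. By Lemma~\ref{lem:active}(i), no plan with $T>t$ is active. The remaining plans depend on coordinates outside $I$ only through $\med_t$.

At most one index $j$ satisfies $|6\eta j-\med_t(\ba)|<3\eta$. Let $i^*$ be that coordinate of block $t$, or its first coordinate if there is none. Throughout the cube, $|\med_t(\bz)-\med_t(\ba)|<\eta$. For every other coordinate $j$ of block $t$ outside $I$, we have $|z^t_j+6\eta j-\med_t(\ba)|>2\eta$. Such entries stay strictly on one side of the median, so they do not affect it.
\end{proof}

We turn to the main step, which controls ties between plans that stop at different scales. Fix $\bx\in\R^{Sn}$. Let $\Omega$ be the set of plans $(T,\mu)$ that are active at some point of $\BB(\bx,10^{-4})$ and satisfy
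\[
N_T(\bx)\geq50\qquad\text{and}\qquad|\mu|\leq\gamma\sqrt K~.
\]
If $\Omega\neq\emptyset$, choose $(T^*,\mu^*)\in\Omega$ with $T^*$ minimal, and put
\[
r:=N_{T^*}(\bx)~,\qquad \cM:=\{k:r/8000\leq2^k\leq10^6r\}~,\qquad \cH:=\{k:2^k>10^6r\}~.
\]
Then $|\cM|\leq34$. By \eqref{eq:kappa}, Lemma~\ref{lem:lip}(ii) and \eqref{eq:K}, we have $50\leq r\leq\bar P+11\leq2^{K-1}$. So there is a scale $k^*\in\cM$ with $r\leq2^{k^*}<2r$.

\begin{lemma}\label{lem:ties}
Every $(T,\mu)\in\Omega$ satisfies
\[
N_T(\bx)>\frac r8\qquad\text{or}\qquad\mu(\cM)+\sum_k\mu_k^*\mu_k\geq\frac1{160}~.
\]
\end{lemma}

\begin{proof}
Suppose that both inequalities fail, so that in particular $T>T^*$. All functions below are evaluated at $\bx$. We will construct a plan whose value is less than $P$.

We first show that $\mu$ and $\mu^*$ nearly agree on $\cH$. Let $\mu':=\mu^{<T^*}$ and $W:=\sum_{s=T^*+1}^T\Gamma_s(\mu)$. By Lemma~\ref{lem:lip}(ii) and \eqref{eq:trunc},
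\begin{equation}\label{eq:two}
V_{T^*,\mu^*}\leq P+1-\kappa_{T^*}~,\qquad V_{T^*,\mu'}\leq P+1-W~.
\end{equation}
Each $\Gamma_s$ is convex in the weights. Hence the plan $(T^*,(\mu^*+\mu')/2)$ gives
\[
P\leq\frac{V_{T^*,\mu^*}+V_{T^*,\mu'}}2-\frac14\sum_k2^k(\mu_k^*-\mu_k')^2+\kappa_{T^*}~.
\]
Combining this with \eqref{eq:two} and $\kappa_{T^*}\leq2r$, we obtain
\[
W\leq2+2r\leq3r~,\qquad\sum_k2^k(\mu^*_k-\mu'_k)^2\leq4+4r\leq5r~.
\]
If $k\in\cH$ and $\mu_{k,t}>0$, then $N_t>r$ by Lemma~\ref{lem:active}(ii), and so $t<T^*$. Thus $\mu'_k=\mu_k$ on $\cH$, and Cauchy--Schwarz yields
\begin{equation}\label{eq:close}
\sum_{k\in\cH}|\mu_k^*-\mu_k|\leq\Big(5r\cdot\frac{2}{10^6r}\Big)^{1/2}<\frac1{160}~.
\end{equation}
Since $\mu_k^*\leq1$ and $\sum_k\mu^*_k\mu_k<1/160$, it also follows that $\sum_{k\in\cH}(\mu_k^*)^2\leq1/80$.

Next, let $T'$ be the first index with $N_{T'}\leq r/8$, so that $T^*<T'\leq T$. By Lemma~\ref{lem:active}(ii), all weight that $\mu$ places on blocks $t<T'$ has scale in $\cM\cup\cH$. By \eqref{eq:close} and $\mu(\cM)<1/160$, this weight is at most $\mu^*(\cH)+1/80$. Therefore
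\begin{equation}\label{eq:gammalow}
\Gamma_s(\mu)\geq8\gamma\,e^{\Xi-400\mu^*(\cH)-5}\qquad\text{for all }s\leq T'.
\end{equation}

We now define a plan $(T',\tilde\mu)$. If $|\mu^*|\geq\mu^*(\cH)+1/40$, take $\tilde\mu:=\mu^*$. Otherwise, obtain $\tilde\mu$ from $\mu^*$ by adding $1/40$ to the entry $(k^*,T^*)$. This is allowed, because then $\sum_k\tilde\mu_k^2\leq1/80+(1/20)^2\leq1$. In both cases $\tilde\mu$ places weight at least $\mu^*(\cH)+1/40$ on blocks $t\leq T^*$. Also $\Xi-400\mu^*(\cH)-10\geq0$, since $|\mu^*|\leq\gamma\sqrt K$. So for $T^*<s\leq T'$, \eqref{eq:gammalow} gives
\[
\Gamma_s(\tilde\mu)\leq8\gamma\,e^{\Xi-400\mu^*(\cH)-10}\leq e^{-5}\,\Gamma_s(\mu)~.
\]
These terms sum to at most $e^{-5}W\leq r/4$. For $s\leq T^*$ we have $\Gamma_s(\tilde\mu)=\Gamma_s(\mu^*)$. The added weight, if any, increases the last two sums in the definition of $V$ by at most
\[
\tfrac1{40}\big(2^{k^*}+2^{-k^*}r^2\big)+\tfrac3{40}2^{k^*}\leq\tfrac{9}{40}r\leq\tfrac r4~.
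\]
Finally, \eqref{eq:kappa} gives $\kappa_{T'}\leq r/4$ and $\kappa_{T^*}\geq r-10$. Using \eqref{eq:two} once more,
\[
P_{T',\tilde\mu}\leq V_{T^*,\mu^*}+\frac{3r}4\leq P+11-\frac r4<P~,
\]
because $r\geq50$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:dir}
Let $c_0:=10^{-11}$. If $N_{S-5}(\bx)=0$, then there is a nonnegative unit vector $\bw$ such that $\inner{-\nabla F(\by),\bw}\geq5c_0\gamma$ for every generic $\by\in\BB(\bx,10^{-4})$.
\end{lemma}

\begin{proof}
All vectors in this proof are nonnegative, so we may discard terms from inner products.

Suppose first that $\nu(\bx)\geq3$. Write $\bq(\bz):=[-\bz-\eta\bone]_+$ and take $\bw:=\bq(\bx)/\nu(\bx)$. Then
\[
\inner{-\nabla F(\by),\bw}\geq\frac{\inner{\bq(\by),\bw}}{\nu(\by)}\geq\frac{\nu(\bx)-1}{\nu(\bx)+1}\geq\frac12~.
\]

Now suppose that $\nu(\bx)<3$. For $\by$ in the ball we have $\nu(\by)\leq4$. At least half of the coordinates of a block are at most $\med_t(\by)$, so $\med_t(\by)\geq-4\sqrt2\gamma-\eta>-6\gamma$. Hence $m_t(\by)>0$ for all $t$.

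Let $T_0\leq S-5$ be the first index with $N_{T_0}(\bx)\leq9$, and let $\bone_0$ be the indicator vector of blocks $T_0,\dots,T_0+5$. For each scale $k$, let $\tau_k$ be the first index with $N_{\tau_k}(\bx)\leq1000\cdot2^k$. Define
\[
\beta_k:=K^{-1/2}+\mathbb{I}[k=0]+\mathbb{I}[k\in\cM]+\mu_k^*~,\qquad
\bw':=\gamma\bone_0+\sum_k\beta_k2^{-k}\bp_{\tau_k}(\bx)~,
\]
where the last two terms of $\beta_k$ are omitted if $\Omega=\emptyset$. Since $\|\beta\|\leq3+\sqrt{34}<9$, Lemma~\ref{lem:orth} gives $\|\bw'\|\leq2\cdot10^4$. Taking $\bw:=\bw'/\|\bw'\|$, it suffices to prove that $\inner{\nabla P(\by),\bw'}\geq10^{-6}\gamma$.

If $N_t(\bx)\leq1000\cdot2^k$ and $N_t(\by)\geq1$, then $t\geq\tau_k$, and so
\begin{equation}\label{eq:corr}
\inner{\bp_t(\by),\bw'}\geq\beta_k2^{-k}\inner{\bp_t(\by),\bp_t(\bx)}\geq\tfrac12\beta_k2^{-k}N_t(\by)^2~.
\end{equation}
Let $(T,\mu)$ be active at $\by$. By Lemma~\ref{lem:active}(ii) and \eqref{eq:corr}, the last term of \eqref{eq:grad} gives
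\begin{equation}\label{eq:mass}
\inner{\nabla P(\by),\bw'}\geq10^{-6}\sum_k\beta_k\mu_k~.
\end{equation}
One of the following four cases holds.
\begin{enumerate}
\item $N_T(\bx)\leq9$. Then $T\geq T_0$. As $N_{T_0}(\by)\leq10$, Lemma~\ref{lem:active}(i) and \eqref{eq:kappa} give $8\gamma(T-T_0)\leq38\gamma$, so $T\leq T_0+4<S$. Since all $m_t(\by)$ are positive, $\nabla h_T(\by)$ is a basis vector in block $T$ or $T+1$. Its inner product with $\gamma\bone_0$ is $\gamma$.
\item $9<N_T(\bx)<50$. By \eqref{eq:corr} with $k=0$, the middle term of \eqref{eq:grad} contributes at least $\gamma N_T(\by)/2\geq\gamma$.
\item $|\mu|>\gamma\sqrt K$. Then $\sum_k\beta_k\mu_k\geq\gamma$, and \eqref{eq:mass} applies.
\item $(T,\mu)\in\Omega$. We use Lemma~\ref{lem:ties}. Under its second alternative, $\sum_k\beta_k\mu_k\geq1/160\geq\gamma$, and \eqref{eq:mass} applies. Under the first, $r/8<N_T(\bx)\leq r$. Then $N_T(\by)\geq r/9$, and $N_T(\by)>10$ because $N_T(\bx)\geq50$. By \eqref{eq:corr} with $k=k^*$, the middle term of \eqref{eq:grad} contributes at least $1/36$.\qedhere
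\end{enumerate}
\end{proof}

We now hide the coordinates in random directions, following the method of \citet{woodworth17} and \citet{carmon20}. To handle iterates of arbitrary norm, we extend the function homogeneously outside a large ball. Let
\[
R:=\frac{E}{c_0\gamma}~,\qquad\zeta(\bx):=\max\{1,\|\bx\|/R\}~,\qquad\Pi(\bx):=\bx/\zeta(\bx)~,
\]
so that $\Pi$ is the projection onto $\BB(\bzero,R)$. For $d\geq16Sn$ and a matrix $U\in\R^{d\times Sn}$, define
\[
f_U(\bx):=\zeta(\bx)\,F\big(U^\top\Pi(\bx)\big)~.
\]
Call $U$ \emph{good} if all its singular values lie in $[\frac12,2]$.

\begin{lemma}\label{lem:rot}
Let $U$ be good. Then $f_U\in\cF_d(10^4,\bar P)$. Moreover, if $N_{S-5}(U^\top\Pi(\bx))=0$, then there is a unit vector $\bv$ such that $\inner{\bg,\bv}\geq c_0\gamma$ for all $\bg\in\partial_{10^{-5}}f_U(\bx)$, and $\inner{\bg,\bv}\geq-c_0\gamma$ for every subgradient $\bg$ of $f_U$ at any point.
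\end{lemma}

\begin{proof}
Clearly $f_U$ is locally Lipschitz, $f_U\geq0$ and $f_U(\bzero)\leq\bar P$. As $U$ has rank $Sn<d$, the map $\by\mapsto U^\top\Pi(\by)$ pulls null sets back to null sets. So for almost every $\by$, the point $\bz=U^\top\Pi(\by)$ is generic and
\[
\nabla f_U(\by)=U\nabla F(\bz)+\big(F(\bz)-\inner{\nabla F(\bz),\bz}\big)\nabla\zeta(\by)~.
\]
By Lemma~\ref{lem:lip}(iii), the last term has norm at most $E/R=c_0\gamma$. With Lemma~\ref{lem:lip}(i), this gives the Lipschitz bound.

Take $\bw$ from Lemma~\ref{lem:dir} at the point $U^\top\Pi(\bx)$. The vector $\bv':=-U(U^\top U)^{-1}\bw$ satisfies $U^\top\bv'=-\bw$ and $\|\bv'\|\leq2$. For $\bv:=\bv'/\|\bv'\|$ and almost every $\by$, we get
\[
\inner{\nabla f_U(\by),\bv}\geq\tfrac12\inner{-\nabla F(\bz),\bw}-c_0\gamma~.
\]
The inner product on the right is always nonnegative. It is at least $5c_0\gamma$ when $\|\by-\bx\|<5\cdot10^{-5}$, because $U^\top\Pi$ is $2$-Lipschitz. Both inequalities pass to subgradients and to their convex combinations.
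\end{proof}

\begin{lemma}\label{lem:sim}
Let the columns $\bu_i$ of $U$ be independent $\mathcal N(\bzero,I_d/d)$ vectors, and run a randomized algorithm with a local oracle on $f_U$. With probability at least $1-2(Sn)^2e^{-d\eta^2/(2R^2)}$, each of its first $(S-5)(n+1)/2$ iterates $\bx$ satisfies $N_{S-5}(U^\top\Pi(\bx))=0$.
\end{lemma}

\begin{proof}
Fix the random seed. For a set $I$ of indices, let $U_I$ be $U$ with the columns outside $I$ replaced by zero. We run the algorithm against a simulated oracle, which keeps a current block $t$ and a set $I$, starting from $t=1$ and $I=\emptyset$. On a query $\bx$, it applies Lemma~\ref{lem:chain} to $\ba=U_I^\top\Pi(\bx)$ and returns the germ of $f_{U_{I\cup\{i^*\}}}$ at $\bx$. It then adds $i^*$ to $I$. After $(n+1)/2$ queries with the same $t$, it adds the rest of block $t$ to $I$ and increments $t$. The hypotheses of Lemma~\ref{lem:chain} hold for the stated number of queries.

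The simulation reads only the columns that it adds to $I$. So when a query $\bx$ is made, the columns outside $I$ are still independent Gaussians given the past. As $\|\Pi(\bx)\|\leq R$, each of them satisfies $|\inner{\bu_i,\Pi(\bx)}|<\eta$, except with probability $2e^{-d\eta^2/(2R^2)}$. There are at most $(Sn)^2$ pairs of a query and a column.

Suppose that no exception occurs. For a query $\bx$ and all $\bx'$ near it, both $U^\top\Pi(\bx')$ and $U_{I\cup\{i^*\}}^\top\Pi(\bx')$ lie in the cube of Lemma~\ref{lem:chain}, and they agree on $I\cup\{i^*\}$. Thus the simulated response is the germ of $f_U$, and $N_{S-5}(U^\top\Pi(\bx))=0$. By induction, the simulated run coincides with the real one.
\end{proof}

It remains to choose the parameters. Let $n$ be the largest odd integer not exceeding $(c_0/(2\cdot10^4))^2A$, and set
\[
K:=\lceil\log_2B\rceil+2~,\qquad S:=\lfloor10^{-18}Be^{-\Xi}\rfloor~.
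\]
If the constant $c$ in the theorem is small enough, then $n\geq10^{10}$ and $\Xi\leq10+\frac12\log B$, so that $S\geq10$. Also $\bar P\leq B$, which gives \eqref{eq:K}.

A Gaussian matrix $U$ as in Lemma~\ref{lem:sim} is good with probability at least $1-2e^{-d/32}$ when $d\geq16Sn$ \citep[Theorem II.13]{davidson01}. We draw $U$ conditioned on being good. Since $R^2/\eta^2=O(4^KSn^5)$, we can take $d=O(A^5B^3\log(AB/p))$ so that the conclusion of Lemma~\ref{lem:sim} has conditional probability at least $1-p$. Define
\[
f(\bx):=\frac{2\cdot10^5\,\delta\eps}{c_0\gamma}\;f_U\Big(\frac{10^{-5}}{\delta}\,\bx\Big)~.
\]
This scaling multiplies gradients by $2\eps/(c_0\gamma)$. By Lemma~\ref{lem:rot}, the Lipschitz constant of $f$ is at most $2\cdot10^4\eps\sqrt n/c_0\leq L$, and its gap is at most $1.6\cdot10^{17}\delta\eps Se^\Xi\leq\Delta$.

An algorithm for $f$ is an algorithm for $f_U$ after rescaling. By Lemmas~\ref{lem:rot} and~\ref{lem:sim}, with probability at least $1-p$, each of its first $Sn/4$ iterates $\bx$ admits a unit vector $\bv$ with
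\begin{equation}\label{eq:final}
\inner{\bg,\bv}\geq2\eps\quad\text{for all }\bg\in\partial_\delta f(\bx)~,\qquad
\inner{\bg,\bv}\geq-2\eps\quad\text{for all subgradients }\bg\text{ of }f~.
\end{equation}
The first inequality shows that $\bx$ is not $(\delta,\eps)$-Goldstein stationary. Finally, $Sn/4=\Omega(ABe^{-\Xi})$ and $\Xi=10+O(\sqrt{\log(B)/A})$. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

We use the following known subroutine, which refines a procedure of \citet{zhang20}.

\begin{lemma}[{\citealp[Algorithm 1 and Corollary 2.5]{davis22}}]\label{lem:step}
Let $f$ be $L$-Lipschitz and $\eps\leq L$. There is a randomized procedure that, given $\bx$, makes $O(A)$ value and gradient queries in expectation, and either certifies that $\bx$ is $(\delta,\eps)$-Goldstein stationary or returns $\bu$ with $\|\bu\|\leq\delta$ and $f(\bx+\bu)\leq f(\bx)-\delta\eps/4$.
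\end{lemma}

The cited result gives termination within $O(A)$ queries with constant probability. The form above follows by restarting. Set
\[
K:=\lfloor\log_2B\rfloor+5,\quad J:=\big\lceil\sqrt{K/A}\,\big\rceil,\quad\ell:=\lceil400AJ\rceil,\quad\sigma:=\frac1{4J},\quad\theta_k:=\frac12-\sigma\Big\lceil\frac k\ell\Big\rceil~.
\]
Since $J\ell\geq K$, we have $\frac12=\theta_0\geq\dots\geq\theta_K\geq\frac14$. We measure the quality of a displacement $\bu$ from $\bx$ at level $k$ by
\[
q_k(\bx,\bu):=\frac{4\,(f(\bx)-f(\bx+\bu))}{2^k\delta\eps}-\frac{\|\bu\|^2}{2(2^k\delta)^2}~.
\]
The algorithm runs $\Move(\bzero,K)$, where $\Move(\bx,k)$ is the following recursion.
\begin{enumerate}
\item If $k=0$, apply Lemma~\ref{lem:step} at $\bx$. If it certifies stationarity, halt the whole algorithm and output $\bx$. Otherwise return its vector $\bu$.
\item If $k\geq1$, compute $\bu:=\Move(\bx,k-1)$. If $q_k(\bx,2\bu)\geq\theta_k$, return $2\bu$.
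\item Otherwise compute $\bv:=\Move(\bx+\bu,k-1)$ and return $\bu+\bv$.
\end{enumerate}
By the parallelogram law,
\begin{equation}\label{eq:par}
q_k(\bx,\bu+\bv)=\frac{q_{k-1}(\bx,\bu)+q_{k-1}(\bx+\bu,\bv)}2+\frac{\|\bu-\bv\|^2}{2(2^k\delta)^2}~.
\end{equation}
By induction, every vector returned at level $k$ has norm at most $2^k\delta$ and quality at least $\theta_k$. If the top call returned, it would decrease $f$ by at least $2^K\delta\eps/16>\Delta$, which is impossible. So the algorithm halts with a stationary point, and it remains to count queries.

\begin{lemma}\label{lem:phase}
Let $k_0$ be a multiple of $\ell$ with $k_0+\ell\leq K$. A call at level $k_0+\ell$ that returns makes at most $\frac34\,2^\ell$ calls at level $k_0$.
\end{lemma}

\begin{proof}
Let $\theta:=\theta_{k_0}-\sigma$, which is the threshold at levels $k_0+1,\dots,k_0+\ell$. For a returning call at level $k=k_0+i$, with $0\leq i\leq\ell$, define its \emph{slack} $s\geq0$ as the quality of the returned vector minus $\theta$. Let $X$ be the number of level-$k_0$ calls it makes, with $X=1$ if $i=0$. Put $\alpha:=1/(50A)$. We prove by induction on $i$ that
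\begin{equation}\label{eq:inv}
X\leq2^{i-1}\big(1+\phi_i(s)\big)~,\qquad\text{where}\quad\phi_i(s):=\frac{s}{\sigma(1+\alpha is)}~.
\end{equation}
For $i=0$, this holds because $s\geq\sigma$. If $i\geq1$ and the call returns in Step 2, then it has a single child, so $X\leq2^{i-1}$.

Suppose that it returns in Step 3, and let $\bar s\geq0$ be the average slack of its two children. On $\BB(\bzero,2^k\delta)$, the function $q_k(\bx,\cdot)$ has Lipschitz constant at most $(4\sqrt A+1)/(2^k\delta)$. Since the test in Step 2 failed,
\[
s\leq q_k(\bx,\bu+\bv)-q_k(\bx,2\bu)\leq\frac{5\sqrt A\,\|\bu-\bv\|}{2^k\delta}~.
\]
Substituting this into \eqref{eq:par} gives $s\geq\bar s+\alpha s^2$, and hence $\bar s\leq s/(1+\alpha s)$. The function $\phi_{i-1}$ is concave and increasing on $[0,\infty)$, and $\phi_{i-1}(s/(1+\alpha s))=\phi_i(s)$. Adding the bounds \eqref{eq:inv} for the two children therefore gives
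\[
X\leq2^{i-1}\big(1+\phi_{i-1}(\bar s)\big)\leq2^{i-1}\big(1+\phi_i(s)\big)~.
\]
This proves \eqref{eq:inv}. The lemma follows, since $\phi_\ell(s)\leq1/(\sigma\alpha\ell)=200AJ/\ell\leq\frac12$.
\end{proof}

By Lemma~\ref{lem:phase}, a returning call at level $k$ makes at most $a_k:=2^k(3/4)^{\lfloor k/\ell\rfloor}$ calls at level $0$. When the algorithm halts, one call per level is in progress, and each of them has at most one finished child. Since $a_{k+1}\geq\frac32a_k$, the total number of level-$0$ calls is at most $1+\sum_{k<K}a_k\leq3a_K$.

Each level-$0$ call costs $O(A)$ queries in conditional expectation. It is also the first level-$0$ descendant of at most $K$ higher calls, each of which needs two function values. So the expected number of queries is $O((A+K)a_K)$.

If $K\geq A$, then $\ell\leq802\sqrt{AK}$. Hence $\lfloor K/\ell\rfloor\geq\sqrt{K/A}/802-1$, and this is trivially true for $K<A$ as well. As $2^K\leq32B$, the expected number of queries is
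\[
O\left(AB\,(1+K/A)\,e^{-c'\sqrt{K/A}}\right)=O\left(AB\,e^{-(c'/2)\sqrt{\log(B)/A}}\right)
\]
for an absolute constant $c'>0$. \qed

\subsection{Proof of Theorem~\ref{thm:lambda}}

A $(\sqrt{\eps/2\lambda},\eps/2)$-Goldstein stationary point is $(\lambda,\eps)$-stationary. So the upper bound follows from Theorem~\ref{thm:upper}, whose parameters are then $\Theta(A)$ and $\Theta(B_\lambda)$.

For the lower bound we argue as in \citet{kornowski26}. Use the distribution of Theorem~\ref{thm:lower} with $\delta:=2\sqrt{\eps/\lambda}$, for which $B=B_\lambda/2$. Let $\bx$ and $\bv$ satisfy \eqref{eq:final}. For every $\by$ and every $\bg\in\partial f(\by)$, we have
\[
\inner{\bg,\bv}+\lambda\|\bx-\by\|^2\geq2\eps~.
\]
Indeed, for $\by\in\BB(\bx,\delta)$ this is the first inequality of \eqref{eq:final}. For other $\by$ it follows from the second, because $\lambda\delta^2=4\eps$. Taking expectations gives $\|\E\bg\|+\lambda\E\|\bx-\by\|^2\geq2\eps$ for every admissible random pair. Thus $\bx$ is not $(\lambda,\eps)$-stationary. \qed

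\section{Discussion}

We characterized the dimension-free complexity of Goldstein and $(\lambda,\eps)$-stationarity for general randomized algorithms, and located the radius below which the standard rates can be improved. The characterization is tight up to a constant factor when $\log B=O(A)$. Beyond that range, it is tight up to the constant in the exponent, which we did not try to optimize.

An exact oracle is a special case of a stochastic one, so Theorem~\ref{thm:lower} also shows that the stochastic method of \citet{cutkosky23} is optimal whenever $\log B=O(A)$. Our faster algorithm uses exact function values. We do not know whether the same speedup is possible from stochastic gradients alone.

Finally, the dimension of our hard instances is polynomial in $A$ and $B$, and is probably far from minimal. In low dimension, cutting-plane methods improve the dependence on $\eps$ \citep{davis22}. The joint dependence of the complexity on $d$, $\delta$ and $\eps$ remains open.

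\end{document}
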